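# Ample stable bundles on surfaces and Nagata's conjecture in higher rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Chern classes of all ample stable vector bundles, of every rank, on the projective plane and on the Hirzebruch surfaces. This answers a question of Huizenga and Kopper. We then prove a higher-rank form of Nagata's conjecture on every smooth projective surface: for a very general stable bundle with large $c_2$, the inequality $c_1^2>c_2$ decides the ampleness of all sufficiently positive real twists. In Picard number one this computes the nef cone of the projectivized bundle, which is usually irrational.

## 1. Introduction

We work over $\mathbb C$. Let $E$ be a torsion-free sheaf of rank $r$ on a smooth projective surface $S$, and let $\xi$ be the tautological class on $\mathbb P(E)=\operatorname{Proj}\operatorname{Sym}E$. We omit pull-back signs. For $L\in N^1(S)_{\mathbb R}$, the twist $E\langle L\rangle$ is called ample or nef if $\xi+L$ is. Its Segre number is

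$$s_2(E\langle L\rangle)=c_1^2-c_2+(r+1)\,c_1\cdot L+\binom{r+1}{2}L^2 .$$

For a vector bundle this equals $(\xi+L)^{r+1}$. In particular an ample bundle satisfies Kleiman's inequality $c_2<c_1^2$ [K]. We study the converse.

### Previous results

Le Potier [LP] studied ample stable bundles of rank two on $\mathbb P^2$. Ishihara [I] classified ample bundles of rank two with $c_2\le 6$ on $\mathbb P^2$ and on the Hirzebruch surfaces $\mathbb F_e$, and with $c_2\le3$ on del Pezzo surfaces.

Huizenga and Kopper asked for which Chern characters the general stable bundle on $\mathbb P^2$ or $\mathbb F_e$ is ample [HK, Question 1.1]. They found necessary conditions on $c_1$. They proved these sufficient when the general bundle is globally generated, and also after the Chern character is replaced by a large multiple. The full question was left open.

Global generation of the general bundle forces $c_2\le\frac12c_1(c_1-K_S)$, roughly half of Kleiman's bound. Beyond this there were particular constructions, such as those of Gieseker [G], with $c_2/c_1^2\to 3/4$, and of Liu and Wan [LW], with $c_2/c_1^2=13/16$.

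For ideal sheaves of points, the question with real twists is Nagata's conjecture, recently proved by OpenAI [O1]; see Tevelev's account [T]. The companion papers [O2, O3] show that, for a fixed ample line bundle, the Seshadri constant at sufficiently many very general points is maximal.

### New results

Let $\ell$ denote a line on $\mathbb P^2$ or a fibre on $\mathbb F_e$. Let $\sigma\subset\mathbb F_e$ be a section with $\sigma^2=-e$.

**Theorem A.** *Let $S$ be $\mathbb P^2$ or $\mathbb F_e$, with any polarization. Let $(r,c_1,c_2)$ be the invariants of a stable bundle with $r\ge2$, other than those of $T_{\mathbb P^2}$. The general stable bundle with these invariants is ample if and only if $c_2<c_1^2$ and*

- *$c_1\cdot\ell\ge r+2$, if $S=\mathbb P^2$;*
- *$c_1\cdot\ell\ge r+1$ and $c_1\cdot\sigma\ge r+1$, if $S=\mathbb F_0$;*
- *$c_1\cdot\ell\ge r+1$ and $c_1\cdot\sigma\ge r$, if $S=\mathbb F_e$ with $e\ge1$.*

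Now let $(S,H)$ be any smooth polarized surface, $\Lambda$ a line bundle and $r\ge2$. For $c_2\gg0$, the moduli space $M_H(r,\Lambda,c_2)$ of semistable sheaves with determinant $\Lambda$ is nonempty and irreducible, and its general point is a slope-stable bundle ([GL], [OG], [HL, Chapters 5 and 9]).

**Theorem B.** *There is an integer $m=m(S,H,r,\Lambda)$ such that, for every $c_2\ge m$, the very general $E\in M_H(r,\Lambda,c_2)$ has the following property. For every $L\in N^1(S)_{\mathbb R}$ with $L-mH$ nef,*

$$E\langle L\rangle\ \text{is ample}\iff s_2(E\langle L\rangle)>0 .$$

Theorem A shows that some positivity assumption on $L$ is needed. We do not make $m$ explicit.

**Corollary 1.** *Given $(S,H)$ and $r\ge2$, there is $m$ such that, whenever $\Lambda-mH$ is nef, every integer $c_2$ with*

$$\frac{r-1}{2r}\Lambda^2+m\le c_2<\Lambda^2$$

*is the second Chern class of an ample slope-stable bundle of rank $r$ and determinant $\Lambda$.*

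The upper bound is exact by Kleiman's inequality. The lower bound is exact up to the constant $m$, by Bogomolov's inequality.

**Corollary 2.** *Suppose $S$ has Picard number one. For $c_2\gg0$ and very general $E\in M_H(r,\Lambda,c_2)$, the nef and pseudoeffective cones of $\mathbb P(E)$ coincide. They are spanned by $H$ and*

$$\xi-\frac{\Lambda}{r}+\sqrt{\frac{2\Delta}{(r+1)H^2}}\;H,\qquad\text{where }\ \Delta=\frac1r\Big(c_2-\frac{r-1}{2r}\Lambda^2\Big).$$

For rank two and $c_1=0$ on $\mathbb P^2$, this boundary class is $\xi+\sqrt{c_2/3}\,H$.

Theorem B follows from a statement about blow-ups.

**Theorem C.** *Let $V$ be any vector bundle of rank $r\ge1$ on $(S,H)$. There is an integer $m$ with the following property. For any $n\ge0$, blow up $n$ very general points of $\mathbb P(V)$, with exceptional divisors $\mathcal E_i$. Then, for every real class $L$ with $L-mH$ nef,*

$$\xi+L-\sum_{i=1}^n\mathcal E_i\ \text{ is nef}\iff n\le s_2(V\langle L\rangle).$$

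For $V=\mathcal O_S$ this is a version of the Nagata–Biran–Szemberg statement that is uniform in the real class $L$. Theorem C is not a case of eventual maximality for a fixed polarization. The critical class $\xi+L$ varies with $n$, is usually irrational, and always has degree one on lines in the fibres.

### Methods

Theorem A uses Lazarsfeld–Mukai bundles. Their ampleness was studied in the globally generated rank-two case by Beauville [Be]. We replace global generation by a dimension count in the Jacobian of a curve.

Section 3 adapts the theta-function degeneration and the row counting of [O1], as presented in [T], to real polygons. It also uses Dumnicki's cutting method [D]. We prove everything we need from these sources.

The main new step is in Section 4. Using degenerations in the spirit of Biran [Bi], we replace $\xi+L$ by the sum of an integral class and a nef class from the surface whose square is almost zero. The pieces removed in the process have exactly integral volume. The problem then reduces to semistability of a bundle on a curve.

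## 2. Proof of Theorem A

**Proposition 2.1.** *Let $S$ be a smooth projective surface with $H^1(\mathcal O_S)=0$, let $r\ge2$, and let $C\subset S$ be a smooth ample curve of genus $g$. Assume:*

*(a) any $r$ distinct points of $C$ impose independent conditions on $|K_C|$;*

*(b) $C\cdot D\ge r\operatorname{mult}_pD$ for every irreducible curve $D\subset S$ and every point $p$.*

*Let $g+r-1\le n<C^2$. Let $A\in\operatorname{Pic}^n(C)$ and an $r$-dimensional subspace $W\subset H^0(A)$ be very general. Then the sequence*

$$0\to E^*\to W\otimes\mathcal O_S\to A\to0\tag{1}$$

*defines an ample bundle $E$ of rank $r$ with $c_1=C$ and $c_2=n$.*

*Proof.* Since $n\ge g+1$, a general $A$ is nonspecial and base point free, and a general $W$ generates it. So $E$ is a vector bundle with the stated Chern classes.

*Step 1: divisors to avoid.* Call an effective divisor $Z$ of degree $n$ on $C$ *bad* if there are distinct points $p_1,\dots,p_k$ and positive integers $n_i,m_i$ such that

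$$Z\ge\sum n_ip_i,\qquad \sum n_i\ge r,\qquad \mathcal O_C\Big(\sum m_ip_i\Big)\in\operatorname{im}(\operatorname{Pic}S\to\operatorname{Pic}C).$$

The group $\operatorname{Pic}S$ is countable. Up to the nonzero scalars $m_i$, the differential of $(p_i)\mapsto\mathcal O_C(\sum m_ip_i)$ is dual to the evaluation map $H^0(K_C)\to\bigoplus K_C|_{p_i}$. By (a) it has rank at least $\min(k,r)$ at every tuple of distinct points. Hence the bad divisors lie in countably many subvarieties of $C^{(n)}$, each of dimension at most

$$k-\min(k,r)+n-\sum n_i\le n-r .$$

For very general $A$, each of these meets $|A|\cong\mathbb P^{n-g}$ in codimension at least $r$. A very general $(r-1)$-plane in $|A|$ misses them all. Thus no nonzero element of $W$ has a bad divisor.

*Step 2: $\xi$ is semiample.* Dualizing (1) gives

$$0\to W^*\otimes\mathcal O_S\to E\to B\to0,\qquad B=\mathcal O_C(C)\otimes A^{-1}.$$

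The base locus of $W^*\subset H^0(\mathbb P(E),\xi)$ is the curve $\mathbb P(B)\cong C$. On it $\xi$ has degree $C^2-n>0$. By the Zariski–Fujita theorem [La, Remark 2.1.32], a line bundle that is ample on its base locus is semiample. It remains to exclude an irreducible curve $\Gamma\subset\mathbb P(E)$ with $\xi\cdot\Gamma=0$.

*Step 3: there is no such curve.* Suppose $\Gamma$ exists, and let $f:\tilde\Gamma\to S$ be the induced nonconstant map from its normalization. Since $\Gamma\ne\mathbb P(B)$, the degree-zero bundle $\xi|_{\tilde\Gamma}$ has a nonzero section coming from $W^*$. So it is trivial, and the composite $W^*\otimes\mathcal O\to f^*E\to\mathcal O$ is a nonzero element $\eta\in W$. Dually, $\eta:\mathcal O\to W\otimes\mathcal O$ factors through $f^*E^*$. By (1), $\eta$ maps to zero in $f^*A$. In particular the curve $D=f(\tilde\Gamma)$ is not $C$.

For $p\in C\cap D$, let $n_p$ be the vanishing order of $\eta$ at $p$. Choose local coordinates $x,y$ with $C=\{y=0\}$ and $x$ general. The vanishing of $\eta$ in $f^*A$ says that

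$$\operatorname{ord}_q(f^*y)\le n_p\operatorname{ord}_q(f^*x)\qquad\text{for all }q\in f^{-1}(p).$$

Summing over $q$ gives $(C\cdot D)_p\le n_p\operatorname{mult}_pD$. Thus every $n_p$ is positive, and

$$C\cdot D\le\Big(\sum_{p\in C\cap D} n_p\Big)\max_p\operatorname{mult}_pD .$$

By (b), $\sum n_p\ge r$. Taking $m_p=(C\cdot D)_p$ shows that $\operatorname{div}(\eta)$ is bad, contrary to Step 1. ∎

Conditions (a) and (b) hold whenever there is a very ample class $P$ such that

$$C-rP\ \text{is nef}\quad\text{and}\quad K_S+C-(r-1)P\ \text{is globally generated}.\tag{2}$$

Indeed, $P\cdot D\ge\operatorname{mult}_pD$, and $|(r-1)P|$ separates any $r$ distinct points.

*Proof of Theorem A.* Necessity is Kleiman's inequality together with [HK, Proposition 3.1]. Assume the conditions hold, and put $\chi=r+\frac12c_1(c_1-K_S)-c_2$.

Suppose first that $\chi\ge r+2$. As $c_1$ is ample, the general stable bundle is globally generated [CH, Theorems 5.1 and 5.2, Corollary 5.3]. Under our conditions on $c_1$ it is then ample, by the main theorem of [HK, §5].

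Suppose now that $\chi\le r+1$. Choose a smooth curve $C\in|c_1|$, of genus $g$. Then (2) holds with $P=\ell$ on $\mathbb P^2$ and with $P=\sigma+(e+1)\ell$ on $\mathbb F_e$. In the second case, use $P\cdot\ell=P\cdot\sigma=1$, $K_S\cdot\ell=-2$, $K_S\cdot\sigma=e-2$, and the fact that nef line bundles are globally generated. Since $-K_S-\ell$ is effective and nonzero,

$$c_2\ \ge\ g-2-K_S\cdot C\ \ge\ g-1+C\cdot\ell\ \ge\ g+r .$$

Proposition 2.1 gives an ample bundle $E$ with the required invariants.

The general line bundle $A(-\ell)$ has degree at least $g-1$, so $H^1(A(-\ell))=0$. By (1), $H^2(E^*(-\ell))=0$, that is, $H^0(E(K_S+\ell))=0$. As $E$ is generically generated by global sections,

$$\operatorname{Ext}^2(E,E(-\ell))=\operatorname{Hom}(E,E(K_S+\ell))^*=0 .$$

So $E$ is prioritary. The stack of prioritary sheaves with given invariants is irreducible [HiL, W], and it contains the stable sheaves as an open substack. Its nonempty open substacks of ample bundles and of stable bundles therefore meet. ∎

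**Remark 2.2.** On a del Pezzo surface of degree $3\le d\le7$, an ample bundle has $c_1+rK_S$ nef [I, Proposition 1.2]. Conversely, this condition gives (2) with $P=-K_S$. So every $c_2$ with $g+r-1\le c_2<c_1^2$ is realized by an ample bundle.

The case $r=2$, $c_1=-2K_S$ was left open in [I, Remark 3.7]. Here $g=d+1$. Together with [I, Theorem 3.9 and Remark 3.12], we find that the possible values are exactly $d\le c_2\le4d-1$.

## 3. Interpolation and polygons

A *staircase* is a nonempty finite subset of $\mathbb N^2$ closed under decreasing coordinates. Let $W$ be a finite-dimensional space of holomorphic functions on a connected complex surface. We say $W$ *interpolates* a list $(D_1,\dots,D_s)$ of staircases if, for some points and some holomorphic coordinates centred at them, the Taylor coefficient map $W\to\bigoplus\mathbb C^{D_j}$ is onto. The points are then automatically distinct.

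This map depends holomorphically on a tuple of finite jets of charts, and such tuples form a connected manifold. If it is onto for one tuple, it is onto for a dense open set of tuples. Hence the property is unchanged by restriction to a connected open subset, by pull-back under a local biholomorphism from a connected surface, and by multiplication by a unit. Moreover, suppose spanning sets of spaces $W_t$ converge locally uniformly to a spanning set of $W_0$. Then any list interpolated by $W_0$ is interpolated by $W_t$ for small $t$.

Write $W\succeq W'$ if $W$ interpolates every list that $W'$ does. For bounded $P\subset\mathbb R^2$, let $W(P)$ be the span of the monomials $z^iw^j$ on $(\mathbb C^*)^2$ with $(i,j)\in P\cap\mathbb Z^2$. For convex polygons, write $P\succeq Q$ if for every $0<\lambda<1$,

$$W(kP)\succeq W(\lambda kQ)\quad\text{for all sufficiently large real }k .$$

This relation is transitive. It is unaffected by applying a real translation or an element of $GL_2(\mathbb Z)$ to either polygon. To prove $P\succeq Q$, it suffices to obtain from $W(kP)$ the monomials of $kQ$ outside a strip of bounded width along its boundary. For large $k$, what remains contains an integer translate of $\lambda kQ$.

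Let $\operatorname{Vol}$ denote twice the area. Let $T(a,b)$ be the triangle with vertices $(0,0),(a,0),(0,b)$, so that $\operatorname{Vol}T(a,b)=ab$.

**Lemma 3.1 (compression).** *Let $P$ be a triangle, or a convex quadrilateral with a horizontal diagonal. Let $h$ be its vertical extent and $c$ the length of its longest horizontal chord. Then $P\succeq T(c,h)$, and $\operatorname{Vol}P=ch$.*

*Proof.* A row of $W(kP)$ has a basis $w^jz^{i_0}(z-1)^i$ with $0\le i\le n_j$. Substitute $z=1+tu$, divide by $t^i$, and let $t\to0$. The limit is $w^ju^i$. Thus we may slide all horizontal chords until they start on the vertical axis. This gives a triangle with a vertical side of length $h$ and with width $c$. Sliding its vertical chords in the same way gives $T(c,h)$. Both operations preserve area. ∎

**Lemma 3.2 (real shears).** *Let $\psi(x)=h-\kappa x$, with $\kappa\ge3/2$ and $\psi(a)\ge0$. Let $P=\{0\le x\le a,\ 0\le y\le\psi(x)\}$. For every real $\gamma$,*

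$$P\succeq P_\gamma:=\{0\le x\le a/2,\ \ \gamma x\le y\le\gamma x+2\psi(2x)\}.$$

*Proof.* For $0<q<1$, let $C_q=\mathbb C^*/q^{\mathbb Z}$, with origin $o$. Realize $C_q\setminus\{o\}$ as a Weierstrass cubic

$$\Phi=z^2-4w^3+g_2w+g_3=0 .$$

For $j\ge0$ with $2j+1\le ka$, put $n_j=\lfloor kh-\kappa(2j+1)\rfloor$. Give $z$ weight $\kappa$ and $w$ weight $1$. Every monomial of $\Phi$ has weight at most $2\kappa$. So $W(kP)$ contains $\Phi^jw^i$ and $\Phi^jzw^i$ for $0\le i\le n_j$. On $C_q$, the span of these $w^i$ and $zw^i$ contains $H^0(C_q,\mathcal O(2n_jo))$.

Use $(\Phi,w)$ as coordinates near a general point of the cubic. Substitute $\Phi=t\zeta$, divide the $j$-th group of functions by $t^j$, and let $t\to0$. We obtain

$$W(kP)\succeq\bigoplus_j\zeta^jH^0(C_q,\mathcal O(2n_jo)),\tag{3}$$

a space of functions on $\mathbb C\times(C_q\setminus\{o\})$.

For even $N>0$ and $i\in\mathbb Z$, put

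$$\vartheta(u)=\sum_{l\in\mathbb Z}(-1)^lq^{l(l-1)/2}u^l,\qquad f_i(u)=\sum_{l\in\mathbb Z}q^{il+Nl(l-1)/2}u^{i+lN}.$$

Then $\vartheta(qu)=-u^{-1}\vartheta(u)$ and $f_i(qu)=u^{-N}f_i(u)$. By the Jacobi triple product, $\vartheta$ vanishes exactly on $q^{\mathbb Z}$, to order one. Hence $f_i/\vartheta^N\in H^0(C_q,\mathcal O(No))$.

Fix $0<\theta<1$ and substitute $u=q^\theta v$ with $\frac12<|v|<2$. The exponent of $q$ in the $l$-th term of $q^{-\theta i}f_i$ is

$$l(i+\theta N)+Nl(l-1)/2 .$$

It is positive for all $l\ne0$ when $-\theta N<i<(1-\theta)N$. Similarly $\vartheta(q^\theta v)\to1$ as $q\to0$. So, for these $i$, the function $q^{-\theta i}f_i/\vartheta^N$ converges uniformly to $v^i$.

Since (3) holds for every $q$,

$$W(kP)\succeq\big\langle \zeta^jv^i:\ -2\theta n_j<i<2(1-\theta)n_j\big\rangle .$$

Up to a boundary strip of bounded width, these exponents are the lattice points of $k$ times

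$$\{0\le x\le a/2,\ \ -2\theta\psi(2x)\le y\le2(1-\theta)\psi(2x)\}.$$

This polygon is a translate of $P_{4\kappa\theta}$. The numbers $4\kappa\theta$ cover all residues modulo $\mathbb Z$, and changing $\gamma$ by an integer is a unimodular transformation. ∎

**Proposition 3.3.** *We have $P\succeq T(\alpha,\operatorname{Vol}(P)/\alpha)$ in each of these cases:*

*(i) $P$ is as in Lemma 3.2, and $0<\alpha\le a/4$;*

*(ii) $P$ is a triangle containing a disc of diameter $\delta$, and $0<\alpha\le\delta/4$.*

*Proof.* First let $P=T(a,b)$ with $b\ge3a/2$. As $\gamma$ ranges over $(-\infty,0]$, the vertical extent of the triangle $P_\gamma$ takes every value in $[2b,\infty)$. Lemmas 3.1 and 3.2 give

$$T(a,b)\succeq T(\alpha,ab/\alpha)\qquad\text{for }0<\alpha\le a/2 .\tag{4}$$

For (i), choose $\gamma$ with $\gamma a/2+2\psi(a)=0$. Then $P_\gamma$ is a triangle or has a horizontal diagonal. So $P\succeq T(a/2,\,2\psi(0)+2\psi(a))$. Now apply (4), which is allowed because $\psi(0)\ge\kappa a$.

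For (ii), Lemma 3.1 gives $P\succeq T(c,h)$ with $c,h\ge\delta$. Apply $(x,y)\mapsto(x,y-x)$ and compress again. This gives $P\succeq T\big(\frac{ch}{c+h},c+h\big)$. The first leg is at least $\delta/2$, and the second is at least four times the first. Apply (4). ∎

**Lemma 3.4 (cutting; cf. [D]).** *Let $\Sigma_1,\Sigma_2\subset\mathbb Z^2$ be finite sets strictly separated by a line. If $W(\Sigma_\nu)$ interpolates a list $\mathbf D_\nu$ for $\nu=1,2$, then $W(\Sigma_1\cup\Sigma_2)$ interpolates the concatenated list.*

*Proof.* Choose $\varphi(i,j)=\alpha i+\beta j+\gamma$ with integer coefficients, negative on $\Sigma_1$ and positive on $\Sigma_2$. Let $J_\nu$ be the Taylor map for $\mathbf D_\nu$. Move the charts for $\mathbf D_1$ by $(z,w)\mapsto(t^\alpha z,t^\beta w)$, and those for $\mathbf D_2$ by the inverse map.

After the two blocks of rows are multiplied by $t^{\pm\gamma}$, the column of a monomial $\mu$ is $(t^{\varphi(\mu)}J_1\mu,\ t^{-\varphi(\mu)}J_2\mu)$. Multiply it by $t^{|\varphi(\mu)|}$ and let $t\to0$. The limit matrix is block diagonal with surjective blocks. ∎

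We now pass from interpolation to nefness. Let $A$ be an ample $\mathbb Q$-divisor on a normal projective surface $Y$. Regard sections as functions by using a local frame on the smooth locus. Write $(Y,A)\succeq P$ if, for every $0<\lambda<1$, we have $H^0(kA)\succeq W(\lambda kP)$ for all large divisible $k$.

Let $x,y$ be local parameters at a smooth point $p$, and let $a,b$ be positive rationals. For divisible $k$, put

$$I_k=(x^iy^j:\ i/a+j/b\ge k).$$

On a normal birational model where this ideal is invertible, define the $\mathbb Q$-divisor $Z(a,b)$ by $I_k\mathcal O=\mathcal O(-kZ(a,b))$. The divisor $e=Z(1,1)$ is the total transform of the ordinary exceptional curve. We have

$$Z(a,b)^2=-ab,\qquad Z(a,b)\cdot e=-\min(a,b),\qquad e^2=-1.\tag{5}$$

**Lemma 3.5.** *Suppose $(Y,A)\succeq P$, and $P$ is cut into triangles $\tau_1,\dots,\tau_s$ by segments from one vertex. Suppose $\tau_j\succeq\lambda_jT(a_j,b_j)$, with $\lambda_j>1$ and $a_j,b_j$ rational. Then $A-\sum_jZ(a_j,b_j)$ is nef for some distinct smooth points $p_j$ and some local parameters at them.*

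*Proof.* Choose $\lambda<1$ with $\lambda^3\lambda_j>1$ for all $j$. For large $k$,

$$W(\operatorname{int}\lambda k\tau_j)\succeq W(\lambda^2k\tau_j)\succeq W(\lambda^3\lambda_jk\,T(a_j,b_j)).$$

The last space consists of polynomials and is invariant under translations of $\mathbb C^2$. So it interpolates its own staircase. For large $k$, this contains the staircase of the ideal $\mathfrak m_{p_j}I_{k,j}$, where $I_{k,j}$ is the ideal above for $(a_j,b_j)$.

By repeated use of Lemma 3.4, the map

$$H^0(kA)\to\bigoplus_j\mathcal O_{p_j}/\mathfrak m_{p_j}I_{k,j}$$

is onto for some $k$, points and coordinates. Only finite jets of the coordinates matter, so we may take them algebraic. By Nakayama's lemma, $\mathcal O(kA)\otimes\prod I_{k,j}$ is generated by global sections at each $p_j$.

Thus $k(A-\sum Z(a_j,b_j))$ has no base points over the $p_j$. It is therefore nonnegative on every irreducible curve that meets their preimages. On all other curves it agrees with $kA$. ∎

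**Lemma 3.6.** *Let $S$ be a smooth projective surface. There are an integer $s$ and a compact subset $\mathcal B$ of the ample cone with these properties.*

*(i) Every rational class is congruent to a class in $\mathcal B$ modulo classes of line bundles.*

*(ii) For every rational $A\in\mathcal B$ there is a polygon $P_A$ with $(S,A)\succeq P_A$ and $\operatorname{Vol}P_A=A^2$. The diagonals from one vertex cut $P_A$ into $s$ triangles, each containing a disc of diameter $24$.*

*Proof.* Fix a smooth curve in $S$ and a point on it. Let $P_A$ be the Newton–Okounkov body of $A$ for this flag. We use three known facts.

1. We have $\operatorname{Vol}P_A=A^2$. The bodies $P_A$ are the slices of one closed convex cone, so they are homogeneous and vary continuously on the ample cone [LM, Theorems A and B].
2. Each $P_A$ is a polygon, and its number of vertices is bounded in terms of the Picard number [KLM, §2].
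3. For compact $K\subset\operatorname{int}P_A$ and large divisible $k$, every lattice point of $kK$ is the valuation of a section of $kA$ ([KK, Theorem 1.6] with [LM, Lemma 2.2]).

In coordinates adapted to the flag, the valuation is the lexicographically least exponent. Substituting $(t^Rz,tw)$ with $R\gg0$, rescaling, and letting $t\to0$ replaces finitely many given sections by their leading monomials. So fact 3 gives $(S,A)\succeq P_A$.

By fact 2, we can choose a rational ample class $A_0$ whose polygon has the largest possible number of vertices. For rational $A$ near $A_0$, the polygon $P_A$ has a vertex near each vertex of $P_{A_0}$. By maximality it has no others. So, on a small closed ball around $A_0$, the diagonals from one vertex give a fixed number of triangles, each containing a disc of a fixed positive diameter. Take $\mathcal B$ to be a large integer multiple of this ball. ∎

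## 4. Proof of Theorem C

Let $M$ be a $\mathbb Q$-Cartier class on a projective variety $X$. Say that $(X,M)$ *holds $n$ points* if $M-\sum\mathcal E_i$ is nef on the blow-up of some $n$ distinct smooth points. For $n=0$ this means that $M$ is nef.

A class that is nef on one fibre of a projective family is nef on a very general fibre [La, Proposition 1.4.14]. So the points may be taken very general. It follows that the property is unchanged by birational pull-back. It also implies the same property for fewer points.

### Four lemmas

**Lemma 4.1.** *Let $\mathcal X\to\mathbb A^1$ be flat and projective, with a $\mathbb Q$-Cartier class $\mathcal M$. Suppose the fibres over $t\ne0$ are $(X,M)$. Suppose $\mathcal X_0$ is generically reduced, with components $Y_i$, and $(Y_i,\mathcal M)$ holds $n_i$ points. Then $(X,M)$ holds $\sum n_i$ points.*

*Proof.* Choose the points on each $Y_i$ in the smooth locus of the morphism. After an étale base change, they extend to disjoint sections. Blow up these sections and subtract the exceptional divisors from $\mathcal M$. The result is nef on each component of the central fibre, hence on a very general fibre. ∎

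**Lemma 4.2.** *If a surface $(Y,A)$ holds $N$ points, then $(Y\times\mathbb P^{r-1},A+h)$ holds $\binom{r+1}2N$ points. Here $h$ is the hyperplane class.*

*Proof.* The pair $(\mathbb P^2\times\mathbb P^{r-1},\mathcal O(1,1))$ holds $\binom{r+1}2$ points, namely the intersection of $r+1$ general divisors in $|\mathcal O(1,1)|$.

Blow up the $N$ points in the central fibre of $Y\times\mathbb A^1$, subtract the exceptional divisors from $A$, and take the product with $\mathbb P^{r-1}$. The central fibre consists of $N$ copies of the pair above and one component on which the class is nef. Apply Lemma 4.1. ∎

**Lemma 4.3.** *Let $G$ be a vector bundle on a smooth projective variety. Let $x_i\in\mathbb P(G)$ lie over distinct points $p_i$, and let $G'$ be the kernel of the corresponding quotient $G\to\bigoplus\mathbb C_{p_i}$. Then $G'\langle L\rangle$ is nef if and only if $\xi+L-\sum\mathcal E_i$ is nef on the blow-up of the $x_i$.*

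*Proof.* The image of $G'$ in $\mathcal O_{\mathbb P(G)}(1)$ is $\mathcal O(1)$ times the ideal of the points $x_i$. This gives a morphism from the blow-up to $\mathbb P(G')$, which pulls the tautological class back to $\xi-\sum\mathcal E_i$. It is an isomorphism away from the $p_i$, and it maps $\mathcal E_i$ isomorphically onto the fibre over $p_i$. So it is surjective, and nefness can be tested after pull-back. ∎

The next lemma needs a bound on the number of points that is independent of the genus.

**Lemma 4.4.** *Let $G$ be a semistable bundle of rank $\rho\ge2$ and degree $0$ on a smooth curve of genus $g\ge\rho^2$. Let $p_1,\dots,p_u$ be distinct points, with $u\ge3\rho^5$. For very general quotients $\phi_i:G_{p_i}\to\mathbb C$, the kernel $G'$ of $G\to\bigoplus\mathbb C_{p_i}$ is semistable.*

*Proof.* Let $K\subset G$ be a subbundle of rank $k$, with $0<k<\rho$, and of degree $-\delta\le0$. The bundle $K^*\otimes G/K$ is nef, of degree $\rho\delta$ and rank at most $\rho^2$. Its largest Harder–Narasimhan slope is therefore at least $\delta/\rho$.

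By Riemann–Roch and Clifford's theorem for bundles [BGN, Theorem 2.1], a semistable bundle $U$ of slope $\mu\ge0$ satisfies

$$h^0(U)\le\deg U+\operatorname{rk}U\cdot\big(1-\min(\mu/2,g)\big).$$

Applying this to the Harder–Narasimhan factors gives

$$h^0(K^*\otimes G/K)\le\beta(\delta):=\rho\delta+\rho^2-\min\Big(\frac{\delta}{2\rho},\,g\Big).$$

Hence the subbundles with given $(k,\delta)$ form a family of dimension at most $\beta(\delta)$.

The requirement $\phi_i(K_{p_i})=0$ imposes $k$ conditions on $\phi_i$. Let $j$ be the number of indices for which it holds. For very general $(\phi_i)$, a dimension count gives $kj\le\beta(\delta)$ for every $K$.

Suppose $G'$ is not semistable. Then some $K\cap G'$ destabilizes it. This subsheaf has degree $-\delta-(u-j)$, so

$$j>\delta+u(1-k/\rho).\tag{6}$$

Since $u\ge j$, this gives $kj>\rho\delta$. Comparing with $kj\le\beta(\delta)$ and using $g\ge\rho^2$, we get $\delta<2\rho^3$. Therefore $j\le\beta(\delta)<3\rho^4$. But (6) also gives $j>u/\rho\ge3\rho^4$, a contradiction. ∎

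### The proof

A nef class has nonnegative top self-intersection, which gives the "only if" part.

For the converse, we may assume $H$ is very ample. It suffices to find $m$ such that $(\mathbb P(V),\xi+L)$ holds $n$ points whenever $L$ is rational, $L-mH$ is nef, and

$$n<s_2(V\langle L\rangle).$$

Indeed, there are only countably many such $L$, so very general points work for all of them at once. For $m$ large, adding an ample class to $L$ strictly increases $s_2$. Real classes and the case of equality therefore follow by taking limits.

Put $\nu=\binom{r+1}2$. Fix $\mathcal B$ and $s$ as in Lemma 3.6. Write $L=L_0+A$, where $L_0$ is the class of a line bundle and $A\in\mathcal B$. Let $\tau_1,\dots,\tau_s$ be the triangles of $P_A$.

**Step 1: a nef class of small square.** Choose rational numbers $v_j<\operatorname{Vol}\tau_j$ so close to $\operatorname{Vol}\tau_j$ that

$$\lambda_j:=\sqrt{\operatorname{Vol}(\tau_j)/v_j}\le\frac65,\qquad \nu\Big(A^2-\sum v_j\Big)<s_2(V\langle L\rangle)-n.\tag{7}$$

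Next choose $a_j\in[4,5]$ such that

$$N_j:=v_j+2a_j\ \text{ is an integer},\tag{8}$$

and put $b_j=v_j/a_j$. Both $a_j$ and $b_j$ are rational. Since $\operatorname{Vol}\tau_j\ge24^2$, we have $v_j\ge400$ and $b_j\ge16a_j$.

As $\lambda_ja_j\le6$, Proposition 3.3(ii) gives $\tau_j\succeq\lambda_jT(a_j,b_j)$. By Lemma 3.5 there are points $p_j\in S$ and local parameters at them such that

$$F:=A-\sum Z_j\ \text{ is nef},\qquad Z_j=Z(a_j,b_j).$$

Let $e_j$ be the divisor $Z(1,1)$ at $p_j$. Let $S'\to S$ be a smooth projective birational model on which all $Z_j$ and $e_j$ are defined. By (5),

$$F^2=A^2-\sum v_j,\qquad (Z_j+e_j)^2=-(N_j+1).\tag{9}$$

**Step 2: reduction to a curve.** On $X'=\mathbb P(V_{S'})$ consider the integral class

$$M=\xi+L_0-\sum e_j .$$

Since $\mathcal B$ is compact, $L_0-(m-m')H$ is nef for a constant $m'$ independent of $L$. By Fujita's vanishing theorem [La, Theorem 1.4.35] and Castelnuovo–Mumford regularity, $V(L_0-(s+1)H)$ is globally generated once $m$ is large. Each $H-e_j$ is base point free, so $M-H$ is base point free. It follows that $|M|$ is base point free and defines a birational morphism onto its image.

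By Bertini's theorem, $r$ general members of $|M|$ meet in a smooth connected curve $\Gamma$. Its image cycle on $S'$ has class $D_0-r\sum e_j$, where $D_0=c_1(V)+rL_0$. Put $d=M^{r+1}$ and $f=F\cdot\Gamma$. Adjunction and (5) give

$$2g(\Gamma)-2=D_0\cdot(D_0+K_S)-sr(r-1),\qquad f=A\cdot D_0-r\sum a_j .$$

Both numbers tend to infinity with $m$, uniformly in $L$ and in the choices of Step 1. Fix $m$ so large that

$$g(\Gamma)\ge(r+1)^2,\qquad u:=\lfloor(r+1)f\rfloor\ge3(r+1)^5 .$$

This $m$ depends only on $S$, $H$ and $V$.

*Claim: $(X',M+F)$ holds $d+u$ points.*

Blow up $\Gamma\times\{0\}$ in $X'\times\mathbb A^1$, and subtract the exceptional divisor from $M+F$. The central fibre is reduced and has two components.

The first is $\operatorname{Bl}_\Gamma X'$, with class $(M-\mathcal E_\Gamma)+F$. This is nef, because $\Gamma$ is cut out by members of $|M|$ and $F$ is nef.

The normal bundle of $\Gamma$ is $M|_\Gamma^{\oplus r}$. So the second component is $\mathbb P(G)$ with class $\xi_G+F|_\Gamma$, where

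$$G=\mathcal O_\Gamma^{\oplus r}\oplus M|_\Gamma .$$

Modify the last summand at $d$ distinct points $q_i$. The result $\mathcal O_\Gamma^{\oplus r}\oplus M|_\Gamma(-\sum q_i)$ is semistable of degree zero. By Lemma 4.4, a very general modification at $u$ further points gives a semistable bundle $G'$ of slope $-u/(r+1)\ge-f$. Thus $G'\langle F|_\Gamma\rangle$ is nef. By Lemma 4.3 the second component holds $d+u$ points. Lemma 4.1 proves the claim.

**Step 3: recovering the volume removed.** We have

$$M+F=\xi+L-\sum(Z_j+e_j).$$

We realize this class on one component of a degeneration of $(\mathbb P(V),\xi+L)$.

Work at one point $p=p_j$ and drop the index. Let $x,y$ be the chosen parameters, and let $t$ be the coordinate on $\mathbb A^1$. Choose a positive integer $R$ with $Rb/a\in\mathbb Z$. For $\alpha,\beta\ge0$ put

$$\varphi(\alpha,\beta)=R\max\Big\{0,\ \ b+1-\frac ba\alpha-\beta,\ \ a+1-\alpha-\beta\Big\},$$

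and let $\Pi=\{(\alpha,\beta,\gamma):\alpha,\beta\ge0,\ \gamma\ge\varphi(\alpha,\beta)\}$. Choose $k$ so that $k\Pi$ has integral vertices. The monomials $x^\alpha y^\beta t^\gamma$ with exponents in $k\Pi$ define an ideal $J$ cosupported at $(p,0)$.

Take the normalized blow-up of $J$, and write $J\mathcal O=\mathcal O(-k\mathcal Z)$. In the étale coordinates $(x,y,t)$, this is the toric variety of $\Pi$, polarized by $-\mathcal Z$. The components of the central fibre correspond to the three facets on the graph of $\varphi$. Their primitive normals are $(0,0,1)$, $(Rb/a,R,1)$ and $(R,R,1)$. Each has last coordinate $1$. So the components have multiplicity one, and projection identifies the lattice of each facet with $\mathbb Z^2$.

The three facets project to the following regions.

1. The Newton polygon with vertices $(0,b+1),(a,1),(a+1,0)$. It is the Minkowski sum of the Newton polygons defining $Z$ and $e$. This component is birational to $S$, and $\mathcal Z$ restricts to $Z+e$ on it.
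2. The trapezoid $Q=\{0\le\alpha\le a,\ 0\le\beta\le b+1-\frac ba\alpha\}$. This component is the polarized toric surface $(Y_Q,A_Q)$ of $Q$.
3. The triangle with vertices $(a,0),(a+1,0),(a,1)$. This component is $(\mathbb P^2,\mathcal O(1))$, which holds one point.

By (8), $\operatorname{Vol}Q=ab+2a=N$ is an integer. Since $a\ge4$ and $b/a\ge3/2$, Proposition 3.3(i) gives

$$(Y_Q,A_Q)\succeq Q\succeq T(1,N).$$

The segments from $(1,0)$ to the lattice points of the opposite side cut $T(1,N)$ into $N$ unimodular triangles. By Lemma 3.5, for every small rational $\epsilon>0$, the class $A_Q-(1-\epsilon)\sum_{i=1}^N\mathcal E_i$ is nef for some $N$ points. It is then nef for very general points. Letting $\epsilon\to0$, we see that $(Y_Q,A_Q)$ holds $N$ points.

**Step 4: the count.** Perform the blow-up of Step 3 at all the points $(p_j,0)\in S\times\mathbb A^1$. Take the projectivization of the pull-back of $V$, with the class $\xi+L-\sum\mathcal Z_j$.

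Its general fibre is $(\mathbb P(V),\xi+L)$. The class on the main component of the central fibre pulls back to $M+F$ on $X'$. So that component holds $d+u$ points, by Step 2. The other components are the products with $\mathbb P^{r-1}$ of the surfaces in items 2 and 3. By Lemmas 4.1 and 4.2, $(\mathbb P(V),\xi+L)$ holds

$$n^*=d+\lfloor(r+1)f\rfloor+\nu\sum(N_j+1)$$

points.

Compute $(M+F)^{r+1}$ in two ways. Using (9) and the fact that $F$ comes from a surface, we get

$$d+(r+1)f+\nu F^2=s_2(V\langle L\rangle)-\nu\sum(N_j+1).$$

Since $d$ and the $N_j$ are integers,

$$n^*=\big\lfloor s_2(V\langle L\rangle)-\nu F^2\big\rfloor .$$

By (7) and (9), $n^*\ge n$. This proves Theorem C. ∎

## 5. Proofs of Theorem B and the corollaries

*Proof of Theorem B.* Ampleness implies $s_2>0$. For the converse, fix a slope-stable bundle $V$ of rank $r$ and determinant $\Lambda$. Let $m_0$ be the constant of Theorem C for $V$. Choose $m\ge\max(m_0+1,c_2(V))$ so that, for all $c_2\ge m$, the space $M_H(r,\Lambda,c_2)$ is irreducible and its general point is a slope-stable bundle.

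Let $c_2\ge m$ and $n=c_2-c_2(V)$. Let $V_n\subset V$ be the modification of Lemma 4.3 at $n$ very general points of $\mathbb P(V)$. It is a torsion-free sheaf with determinant $\Lambda$ and second Chern class $c_2$. It is slope-stable because it agrees with $V$ outside finitely many points. Also

$$s_2(V_n\langle L\rangle)=s_2(V\langle L\rangle)-n .$$

Suppose $L-mH$ is nef and $s_2(V_n\langle L\rangle)>0$. By Theorem C and Lemma 4.3, $V_n\langle L-\epsilon H\rangle$ is nef for small $\epsilon>0$. The twist $V_n\langle L+tH\rangle$ is ample for $t\gg0$. Taking a convex combination shows that $V_n\langle L\rangle$ is ample.

Let $\Omega\subset N^1(S)_{\mathbb R}$ be the set of all $L$ for which $V_n\langle L\rangle$ is ample. It is open and convex, so it is the convex hull of its rational points.

Ampleness is open in any projective family, with no flatness assumption [La, Theorem 1.2.17]. Apply this to $\operatorname{Proj}\operatorname{Sym}$ of the universal sheaf over the stable locus of the Quot scheme. For each rational $L\in\Omega$, the twist $E\langle L\rangle$ is then ample for $E$ in a nonempty open subset of $M_H(r,\Lambda,c_2)$.

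By irreducibility, a very general $E$ lies in all of these countably many open sets. By convexity, $E\langle L\rangle$ is ample for every $L\in\Omega$. ∎

*Proof of Corollary 1.* The group $\operatorname{Pic}(S)/r\operatorname{Pic}(S)$ is finite. Write $\Lambda=\Lambda_0+rL$, with $\Lambda_0$ in a fixed finite set of representatives and $L$ a line bundle. Twisting by $L$ preserves slope stability and the number $c_2-\frac{r-1}{2r}c_1^2$. If $m$ is large enough, the hypotheses of Theorem B therefore hold for $\Lambda_0$ and $L$. The Segre number of the twisted bundle is $\Lambda^2-c_2>0$, so it is ample. ∎

*Proof of Corollary 2.* For $L=tH-\Lambda/r$ we have

$$s_2(E\langle L\rangle)=\binom{r+1}2t^2H^2-r\Delta .$$

The positive root $t_0$ tends to infinity with $c_2$. So, for large $c_2$, Theorem B shows that $\xi-\Lambda/r+tH$ is ample for all $t>t_0$. The class with $t=t_0$ is nef with top self-intersection zero, and so is $H$. Neither is big. Since $N^1(\mathbb P(E))_{\mathbb R}$ has dimension two, they span both the nef and the pseudoeffective cone. ∎
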